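\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Cv}{\CC_v}
\newcommand{\PCv}{\PP^1(\Cv)}
\newcommand{\PBerk}{\PP^1_{\textup{an}}}
\newcommand{\Dbar}{\overline{D}}
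\newcommand{\DbarBerk}{\overline{D}_{\textup{an}}}
\newcommand{\JBerkf}{\mathcal{J}_{\textup{an},f}}
\newcommand{\JBerkg}{\mathcal{J}_{\textup{an},g}}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Density of hyperbolicity]{Density of hyperbolicity in non-archimedean dynamics of residue characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Over any complete, algebraically closed non-archimedean field of residue characteristic zero, we prove that the rational functions of degree $d\geq 2$ with no critical point in their Julia set are dense, and that they are precisely the $J$-stable ones. Both statements come from a transversality theorem that holds for all Julia critical points, recurrent or not.
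\end{abstract}

\maketitle

\section{Introduction}

The notation below is in force everywhere except in Example~\ref{ex:padic}.

\begin{tabbing}
\hspace{5mm} \= \hspace{17mm} \= \kill
\> $\Cv$ \> an algebraically closed field, complete under a nontrivial \\
\> \> non-archimedean absolute value $|\cdot|$, whose residue field \\
\> \> has characteristic zero. \\
\> $\calO$ \> the closed unit disk of $\Cv$. \\
\> $d$ \> an integer, at least $2$. \\
\> $\NN$, $\NN_0$ \> the positive and the nonnegative integers.
\end{tabbing}

The basic example of such a field is the completed field of Puiseux series over $\CC$, which governs degenerations of complex rational maps.

The rational functions of degree $d$ over $\Cv$ form an open subset $\Rat_d(\Cv)$ of $\PP^{2d+1}(\Cv)$. Each $f\in\Rat_d(\Cv)$ acts on the Berkovich line $\PBerk$, with Julia set $\JBerkf$ and type~I Julia set $J_f:=\JBerkf\cap\PCv$; see \cite{BR10,Ben19}. Critical points are always understood to be of type~I, so that there are $2d-2$ of them, counted with multiplicity. We call $f$ \emph{hyperbolic} if none of them lies in $J_f$. This usage goes back to Benedetto \cite{Ben01}, who proved that for maps over $p$-adic fields the condition is equivalent to an expansion property. We call $f$ \emph{$J$-stable} if for every $g$ near $f$ in $\Rat_d(\Cv)$, some homeomorphism $\JBerkf\to\JBerkg$ conjugates $f$ to $g$ and carries $J_f$ onto $J_g$.

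In complex dynamics, hyperbolic maps are $J$-stable, and $J$-stable maps are dense, by the work of Ma\~n\'e, Sad, and Sullivan \cite{MSS83}. Fatou's conjecture asserts that hyperbolic maps are dense, or equivalently, that every $J$-stable map is hyperbolic.

On the non-archimedean side, T.~Silverman \cite{TSil17} and Roy \cite{Roy26} related the motion of Julia sets over Berkovich parameter spaces to the behavior of periodic points. Lee \cite{Lee19} obtained stability for expanding maps. Benedetto and Lee \cite[Theorem~1.1]{BL22} then proved that $f$ is $J$-stable whenever it has \emph{bounded contraction}, meaning that for some $\delta>0$, the spherical derivatives of its iterates satisfy
\begin{equation}
\label{eq:bc}
(f^n)^{\natural}(\zeta)\geq\delta \qquad (\zeta\in\JBerkf,\ n\in\NN).
\end{equation}
This leaves open whether condition~\eqref{eq:bc} is necessary, and whether it is typical. For both questions, one needs to know that a Julia critical point can always be perturbed out of the Julia set. The closest earlier result is due to Kiwi and Nie \cite{KN22}. They proved this for tame polynomials whose Fatou set is the basin of infinity, and they conjectured it for all polynomials. Their argument uses B\"ottcher coordinates and the removability of the Julia set, neither of which is available for a general rational function.

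We answer both questions by proving the analogue of Fatou's conjecture over $\Cv$, for rational functions of every degree.

\begin{theorem}
\label{MAIN}
The hyperbolic maps form an open and dense subset of $\Rat_d(\Cv)$. Moreover, for $f\in\Rat_d(\Cv)$ the following are equivalent.
\begin{enumerate}
\item $f$ is hyperbolic.
\item $f$ has bounded contraction.
\item $f$ is $J$-stable.
\item For every $g$ near $f$, the maps $f|_{J_f}$ and $g|_{J_g}$ are topologically conjugate.
\end{enumerate}
\end{theorem}

In particular, the converse of the theorem of Benedetto and Lee holds over $\Cv$. Theorem~\ref{MAIN} rests on the following rigidity theorem, according to which Julia critical points impose independent conditions on the parameters. No assumption is made on their recurrence, or on the growth of derivatives along their orbits. The terminology is explained in Section~\ref{sec:families}.

\begin{theorem}
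\label{RIGID}
Let $(f_t)_{t\in\calO^n}$ be an analytic family in $\Rat_d(\Cv)$, with marked critical points $c_1,\ldots,c_m$. Suppose that each $c_i$ is passive at $t=0$ and that $c_i(0)\in J_{f_0}$. Then the differential of $t\mapsto f_t$ has rank at most $2d+1-m$.
\end{theorem}

The same method also gives a statement about a single map. Recall that the field of moduli of $f$ is the field generated over $\QQ$ by the coordinates of the conjugacy class of $f$ in the moduli space $\mathrm{M}_d$; see \cite[Chapter~4]{Sil07}.

\begin{theorem}
\label{MODULI}
Let $f\in\Rat_d(\Cv)$ have field of moduli $k_f$. Let $r$ be the transcendence degree over $\QQ$ of the residue field of $k_f$, and let $s$ be the rational rank of $|k_f^{\times}|$. Then at least $\max\{1,r+s\}$ critical points of $f$, counted with multiplicity, lie in the Fatou set.
\end{theorem}

The proofs start from Thurston's principle that pushing forward contracts the $L^1$ norm of a complex quadratic differential \cite{DH93}. Epstein \cite{Eps99} developed its infinitesimal form, and Levin \cite{Lev02}, Avila \cite{Avi02}, and Makienko \cite{Mak05} applied it to infinite critical orbits under summability hypotheses. We carry the principle over to $\Cv$ by approximating $f$ by degenerating complex maps, a correspondence used in the opposite direction in, for example, \cite{Kiw06,Luo22}. The outcome is Proposition~\ref{prop:invariant}: the pointwise norm of an almost invariant quadratic differential is exactly invariant wherever it exceeds the error. This forces such a differential to be small near Julia critical points, uniformly in the number of its poles. A separate argument shows that a failure of transversality would produce one that is not small there.

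We do not prove Theorem~\ref{MAIN} in positive residue characteristic, where Proposition~\ref{prop:invariant} is false. We also note that Benedetto and DeMarco have announced work on critical points and $J$-stability \cite{BD26}. The elementary implication (a)$\Rightarrow$(b) may overlap with their work, and we claim no priority for it.

Section~\ref{sec:prelim} collects background, and Section~\ref{sec:quad} treats quadratic differentials. Sections~\ref{sec:basic} and~\ref{sec:tech} contain the lemmas on disks and on Julia critical points. The three theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:ex} gives examples.

\section{Preliminaries}
\label{sec:prelim}

We write $D(a,r)$ and $\Dbar(a,r)$ for the open and closed disks in $\Cv$ with center $a$ and real radius $r>0$. We write $\DbarBerk(a,r)$ for the closed Berkovich disk, and $\zeta(a,r)$ for its boundary point. Throughout, $f\in\Rat_d(\Cv)$.

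\subsection{Disks and pullbacks}
\label{sec:disks}

Suppose that $f$ has no pole in $D=\Dbar(a,r)$, and expand it as $\sum a_i(z-a)^i$. Then $f(D)=\Dbar(a_0,r')$ and $f(\zeta(a,r))=\zeta(a_0,r')$, where $r'=\max_{i\geq1}|a_i|r^i$. The largest index $e$ attaining this maximum is the degree of $f$ on $D$. Thus $\log r'$ is a strictly increasing convex function of $\log r$, with right derivative $e$. Since $|i|=1$ for all $i\in\NN$, the disk $D$ contains exactly $e-1$ critical points, counted with multiplicity. If it contains none, then $f$ multiplies all distances in $D$ by $|f'(a)|$.

A \emph{pullback} of order $k\in\NN_0$ of a closed disk $E$ is a closed disk $P$ with $f^k(P)=E$. A given point lies in at most one pullback of $E$ of each order. If $x\in P$, and $E'\subsetneq E$ is a closed disk containing $f^k(x)$, then $x$ lies in a pullback $P'\subsetneq P$ of $E'$ of order $k$. If no critical point belongs to two of the disks $P,f(P),\ldots,f^{k-1}(P)$, then the degree of $f^k$ on $P$ is at most
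\[ \Delta:=2^{2d-2}. \]

\subsection{The Berkovich line}
\label{sec:berk}

We denote the seminorm at a point $\zeta$ by $\|\cdot\|_\zeta$. Let $\HH$ be the set of points $\zeta(a,r)$, that is, the points of types II and~III. With the metric for which $[\zeta(a,r),\zeta(a,r')]$ has length $|\log(r'/r)|$, it is a tree, invariant under $f$ and $f^{-1}$. Topological terms for subsets of $\HH$ refer to this metric. A \emph{direction} at $\zeta\in\HH$ is a component of $\PBerk\smallsetminus\{\zeta\}$.

The following facts can be found in \cite[Chapter~9]{BR10}. The local degrees $\deg_\zeta f$ at the preimages of any point add up to $d$. The map $f$ sends an initial segment of each direction at $\zeta$ onto an initial segment of a direction at $f(\zeta)$, stretching it by a positive integer factor. The factors of the directions at $\zeta$ lying over a given direction at $f(\zeta)$ add up to $\deg_\zeta f$. Consequently, if $I\subseteq\HH$ is a compact segment, then each component of $f^{-1}(I)$ is a finite tree in which all points of $I$ have the same number of preimages, counted with local degree.

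\subsection{Normalized maps}
\label{sec:normal}

We say that $f$ is \emph{normalized} if it maps $\PCv\smallsetminus\calO$ into itself. Equivalently, $f=F/G$ with $F,G\in\calO[z]$, where $F$ is monic of degree $d$ and the coefficient of $z^d$ in $G$ has absolute value less than~$1$. This is an open condition. Every map has a normalized conjugate, obtained by moving a nonrepelling fixed point to $\infty$ and rescaling, as in the proof of \cite[Lemma~4.1]{BL22}. All the statements in our theorems are invariant under conjugation; for~\eqref{eq:bc}, see the same proof.

Let $f$ be normalized. Then $\JBerkf\subseteq\DbarBerk(0,1)$. If $f(\zeta)\in\DbarBerk(0,1)$, then
\begin{equation}
\label{eq:res}
\|G\|_\zeta=\max\{\|F\|_\zeta,\|G\|_\zeta\}\geq|\Res(F,G)| .
\end{equation}
Hence any disk of radius less than $|\Res(F,G)|$ about such a point $\zeta$ is also mapped into $\DbarBerk(0,1)$.

A closed disk $D\subseteq\calO$ is \emph{trapped} if $f^n(D)\subseteq\calO$ for all $n\in\NN$. This is the case whenever $f^k(D)\subseteq D$ for some $k\in\NN$. On a trapped disk of radius $r$, all iterates of $f$ are $r^{-1}$-Lipschitz. It follows that $x\in J_f$ if and only if the orbit of $x$ stays in $\calO$ and no disk containing $x$ is trapped. We will also use the fact that $J_f$ has no isolated points \cite{Hsi00}, \cite[Chapter~5]{Sil07}.

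\subsection{Families and tangent vectors}
\label{sec:families}

An \emph{analytic family} $(f_t)_{t\in\calO^n}$ is given by $f_t=F_t/G_t$, where the coefficients lie in the Tate algebra $\Cv\langle t\rangle=\Cv\langle t_1,\ldots,t_n\rangle$, and $\deg f_t=d$ for all $t$. Analytic maps $c_1,\ldots,c_m:\calO^n\to\PCv$ are \emph{marked critical points} if for each $t$, the divisor $\sum_i[c_i(t)]$ is at most the critical divisor of $f_t$. We say $c_i$ is \emph{passive} at $0$ if the maps $t\mapsto f_t^k(c_i(t))$, for $k\in\NN_0$, are equicontinuous at $0$ in the chordal metric.

The tangent space to $\Rat_d$ at $f=F/G$ is the space of global sections of the pullback by $f$ of the tangent bundle of $\PP^1$. Explicitly, it is the $(2d+1)$-dimensional space
\[ T_f:=\big\{ H/G^2 \,\big|\, H\in\Cv[z],\ \deg H\leq 2d\big\}. \]

\section{The norm of a quadratic differential}
\label{sec:quad}

The following norm is a special case of the one studied in \cite{Tem16}.

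\begin{definition}
For $\omega=g(z)\,dz^k$ with $g\in\Cv(z)$, and for $\zeta\in\HH$, set
\[ |\omega|_\zeta:=\|g\|_\zeta\,\diam(\zeta)^k. \]
Let $\calQ$ be the space of rational quadratic differentials $g(z)\,dz^2$ having at most simple poles on $\PCv$. For $q\in\calQ$, set $\|q\|:=\sup_{\zeta\in\HH}|q|_\zeta$.
\end{definition}

Factoring $g$ shows that for $\omega\neq0$, the function $\log|\omega|$ is piecewise linear on segments, and that its slope at $\zeta$ in a direction $B$ is
\begin{equation}
\label{eq:slope}
-k-\deg\big(\operatorname{div}(\omega)|_B\big).
\end{equation}
For $0\neq q\in\calQ$, let $\Gamma_q$ be the finite tree spanned by the zeros and poles of $q$. By~\eqref{eq:slope}, the function $\log|q|$ is linear on each edge of $\Gamma_q$, tends to $-\infty$ at the ends of $\Gamma_q$, and decreases with slope $-2$ as one moves away from $\Gamma_q$. In particular, $\|q\|<\infty$.

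We also have
\begin{equation}
\label{eq:tame}
\diam\big(f(\zeta)\big)=\|f'\|_\zeta\,\diam(\zeta),
\quad\text{and hence}\quad |f^*\omega|_\zeta=|\omega|_{f(\zeta)};
\end{equation}
compare \cite[Section~3]{FRL25}. Indeed, for $\zeta$ of type~II, affine coordinate changes in the source and target reduce us to the case $\zeta=f(\zeta)=\zeta(0,1)$. The reduction of $f$ is then nonconstant, so it has nonzero derivative. The general case follows by continuity along segments.

The pushforward of $q=g(z)\,dz^2$ is
\[ f_*q:=\bigg(\sum_{f(y)=z}\frac{g(y)}{f'(y)^2}\bigg)dz^2 , \]
and $f_*\calQ\subseteq\calQ$. The sum is a field trace, and the extensions of the absolute value $\xi\in\HH$ are the preimages of $\xi$. Therefore~\eqref{eq:tame} gives
\begin{equation}
\label{eq:trace}
|f_*q|_\xi\leq\max_{f(\zeta)=\xi}|q|_\zeta .
\end{equation}

To go further, we pass to $\CC$, whose usual absolute value we denote by $|\cdot|_\infty$. The next lemma is a form of the well-known approximation of tropical varieties by amoebas \cite{Ber71,Jon16}.

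\begin{lemma}
\label{lem:special}
Let $A\subseteq\Cv$ be a finitely generated $\QQ$-algebra, and let $\Sigma\subseteq A\smallsetminus\{0\}$ be finite. There are homomorphisms $\phi_n:A\to\CC$ and positive numbers $t_n\to0$ such that $|\phi_n(a)|_\infty^{t_n}\to|a|$ for all $a\in\Sigma$.
\end{lemma}

\begin{proof}
Fix $u\in\Cv$ with $0<|u|<1$, and let $k$ be the algebraic closure of $\QQ(u)$ in $\Cv$. The theory of algebraically closed, nontrivially valued fields is model complete \cite{Rob56}. Hence there are homomorphisms $\psi:A\to k$ for which $|\psi(a)|$ is as close as we wish to $|a|$, for all $a\in\Sigma$. Since $|\cdot|$ is trivial on $\QQ$, the field $k$ embeds isometrically in the field of convergent complex Puiseux series in $u$. Let $\psi_j$ be $\psi$ followed by substitution of the real number $|u|^j$ for $u$. This is defined for large $j$, and $|\psi_j(a)|_\infty^{1/j}\to|\psi(a)|$. Now take a diagonal sequence.
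\end{proof}

\begin{lemma}
\label{lem:thurston}
Let $q\in\calQ$ and $\kappa>\|q-f_*q\|$, and suppose that the set $U:=\{\zeta\in\HH : |q|_\zeta>\kappa\}$ is nonempty. Then $f_*q\neq0$, and for the rational function $R:=q/f^*f_*q$, the quantity $\|R\|_\zeta$ is constant and at most $1$ on each component of $U$.
\end{lemma}

\begin{proof}
Put $Q:=q-f_*q$. We have $f_*q\neq0$ because $\|Q\|<\|q\|$. If the second conclusion fails, then $U$ contains a segment on which $\log\|R\|$ is linear and is either nonconstant or positive. After an affine conjugation, we may assume that this segment consists of points $\zeta(0,r)$, that it has $\zeta_0:=\zeta(0,1)$ in its interior, and that $q$ and $R$ have no zeros or poles of absolute value~$1$. Let $az^j\,dz^2$ and $bz^k$ be the dominant terms of $q$ and $R$ there, obtained by replacing each linear factor $z-w$ by $z$ if $|w|<1$, and by $-w$ if $|w|>1$. Then
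\[ |a|=|q|_{\zeta_0}>\|Q\|,\qquad\text{and either } k\neq0 \text{ or } |b|>1 .\]

Apply Lemma~\ref{lem:special}, taking $\Sigma$ to contain the nonzero elements among the leading coefficients, the finite zeros and poles, and the differences of the finite zeros and poles, of $q$, $f_*q$, $Q$, and $R$. We take $A$ to contain $\Sigma$, the coefficients of $f$, and the inverses of finitely many elements, so that degrees, multiplicities, and the identities defining $f_*q$, $Q$, and $R$ are preserved by all homomorphisms $A\to\CC$. Applying $\phi_n$ gives complex objects $f_n$, $q_n$, $Q_n$, $R_n$, $a_n$, $b_n$. Absolute values of these objects are complex ones, and constants denoted $C$ are independent of $n$.

By the triangle inequality,
\begin{equation}
\label{eq:deficit}
\delta_n:=\int_\CC|q_n|-\int_\CC|(f_n)_*q_n|\leq\int_\CC|Q_n| .
\end{equation}
Locally, $(f_n)_*q_n$ is a sum $p=p_1+\cdots+p_d$ over the inverse branches of $f_n$, and $p_i/p$ is the value of $R_n$ on the $i$-th branch. The nonnegative quantity $\sum|p_i|-|p|$ equals $\sum|p_i|(1-\cos\arg(p_i/p))$, and it is at least $|p_i|-|p|$ for each $i$. Changing variables, we obtain
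\[ \delta_n=\int_\CC|q_n|\,(1-\cos\arg R_n)
\quad\text{and}\quad
\delta_n\geq\frac1d\int_\CC|q_n|\max\big\{0,1-|R_n|^{-1}\big\}. \]
The zeros and poles of $q_n$ and $R_n$ all tend to $0$ or $\infty$. Thus, uniformly on the complex annulus $1\leq|z|\leq2$,
\[ q_n=a_nz^j(1+o(1))\,dz^2\quad\text{and}\quad R_n=b_nz^k(1+o(1)). \]
Restrict the integrals to this annulus. Using the first formula if $k\neq0$, and the second if $|b|>1$ (in which case $b_n\to\infty$), we find that
\begin{equation}
\label{eq:lower}
|a_n|\leq C\delta_n\quad\text{for all large } n.
\end{equation}
This is already a contradiction if $Q=0$.

Otherwise, write $Q=\lambda\prod_i(z-w_i)^{m_i}dz^2$ with the $w_i$ distinct, so that $m_i\geq-1$ and $\sum m_i\leq-3$. Let $\lambda_n$ and $w_{i,n}$ be the images under $\phi_n$. If $w_{\ell,n}$ is the nearest of these points to $z\in\CC$, at distance $r$, then each $|z-w_{i,n}|$ is within a factor $2$ of $\max\{r,|w_{i,n}-w_{\ell,n}|\}$. Therefore
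\[ \int_\CC|Q_n|\leq C\sum_\ell\int_0^\infty h_{\ell,n}(r)\,\frac{dr}{r}, \]
where
\[ h_{\ell,n}(r):=|\lambda_n|\,r^2\prod_i\max\{r,|w_{i,n}-w_{\ell,n}|\}^{m_i}. \]
The function $h_{\ell,n}$ is piecewise monomial, with exponent at least $1$ near $0$ and at most $-1$ near $\infty$. Its break points are among the numbers $|w_{i,n}-w_{\ell,n}|$ with $i\neq\ell$, whose logarithms are $O(1/t_n)$. Hence its integral is at most $C/t_n$ times its largest value at one of these numbers. It follows that
\[ \limsup_{n\to\infty}\Big(\int_\CC|Q_n|\Big)^{t_n}
\leq\max_{i\neq\ell}|Q|_{\zeta(w_\ell,|w_i-w_\ell|)}\leq\|Q\| . \]
Together with~\eqref{eq:deficit} and~\eqref{eq:lower}, this gives $|a|\leq\|Q\|$, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:invariant}
Let $q\in\calQ$, let $\kappa>\|q-f_*q\|$, and let $U:=\{\zeta\in\HH : |q|_\zeta>\kappa\}$. Then $f(U)=U$, and
\[ |q|_{f(\zeta)}=|q|_\zeta\quad\text{for all }\zeta\in U. \]
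\end{proposition}

\begin{proof}
We may assume $U\neq\varnothing$. By the ultrametric inequality, $U$ is also the set where $|f_*q|>\kappa$, and $|f_*q|=|q|$ on $U$. Each component of $U$ meets $\Gamma_q$, so there are only finitely many components.

By~\eqref{eq:tame}, we have $\|R\|_\zeta=|q|_\zeta/|f_*q|_{f(\zeta)}$. Lemma~\ref{lem:thurston} therefore shows that $f(U)\subseteq U$, so $f$ induces a self-map of the set of components of $U$. By~\eqref{eq:trace}, each $\xi\in U$ has a preimage $\zeta$ with $|q|_\zeta\geq|f_*q|_\xi$. This point lies in $U$, and $\|R\|=1$ on its entire component. Thus $f(U)=U$, and the components on which $\|R\|=1$ already map onto the whole finite set of components. Hence $\|R\|=1$ on all of $U$.
\end{proof}

\section{Basic Lemmas}
\label{sec:basic}

In this section and the next, $f$ is normalized.

\begin{lemma}
\label{lem:preimage}
Let $E\subseteq\calO$ be a closed disk containing at most one critical value. Then every point of $f^{-1}(E)$ lies in a pullback of $E$ of order~$1$.
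\end{lemma}

\begin{proof}
Write $E=\Dbar(b,r)$, where $b$ is the critical value if there is one. Enlarging $E$ slightly if necessary, we may assume that $r\in|\Cv^\times|$. A component $X$ of $f^{-1}(\DbarBerk(b,r))$ is the complement of $k\geq1$ disjoint open disks, and it contains $\ell\geq1$ distinct preimages of $b$. On $X$, the form $\omega:=f^*(dz/(z-b))$ has $\ell$ simple poles and no other zeros or poles.

An initial segment of each complementary disk is mapped into the ray from $\zeta(b,r)$ to $\infty$, so $|\omega|=1$ along it, by~\eqref{eq:tame}. By~\eqref{eq:slope}, the divisor of $\omega$ has degree $-1$ on each such disk. Its total degree is $-2$, whence $k=\ell=1$. Since $\infty\notin X$, the set $X$ is a closed disk.
\end{proof}

Let $\sigma$ be the minimum of $1$ and the distances between distinct finite critical values of $f$. For $0<s\leq1$, define
\[ \eta(s):=\big(\sigma^{2d-2}s\big)^{\Delta}\leq s. \]

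\begin{lemma}
\label{lem:collapse}
Let $D\subseteq\calO$ be a closed disk of radius $s$ that is not trapped. If $f^n(D)\subseteq\calO$, then $\rad f^n(D)\geq\eta(s)$.
\end{lemma}

\begin{proof}
Set $D_k:=f^k(D)$ for $0\leq k\leq n$. If a closed disk $E\subseteq\calO$ contains some $D_k$, let $t(E)$ be the least such $k$. Note that $E$ is not trapped. Call $E$ \emph{terminal} if $t(E)=0$, or if $E$ contains two distinct critical values. If $E$ is not terminal, let $\pi(E)$ be its pullback of order $1$ containing $D_{t(E)-1}$, which exists by Lemma~\ref{lem:preimage}. Since $t(\pi(E))<t(E)$, the \emph{chain} $E,\pi(E),\pi^2(E),\ldots$ ends at a terminal disk $\pi^\ell(E)$.

The disks of a chain are pairwise disjoint. Indeed, let $i<j$. If $\pi^j(E)\subseteq\pi^i(E)$, then $t(\pi^i(E))\leq t(\pi^j(E))$, which is false. If $\pi^i(E)\subseteq\pi^j(E)$, then $f^{j-i}$ maps $\pi^j(E)$ into itself, so that it is trapped. In particular, $f^\ell$ has degree at most $\Delta$ on $\pi^\ell(E)$.

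Write $D_n=\Dbar(x,r)$. For $\rho\in[r,1]$, let $P_\rho$ be the terminal disk of the chain of $\Dbar(x,\rho)$. The map $\rho\mapsto P_\rho$ is injective. For if $P_\rho=P_{\rho'}$, then one of $\Dbar(x,\rho)$ and $\Dbar(x,\rho')$ occurs in the chain of the other, and since they intersect, they are equal.

As $E$ grows, $t(E)$ can only decrease, and a terminal disk stays terminal. Also, $\pi(E)$ grows with $E$ as long as $t(E)$ is constant. Thus $[r,1]$ is a finite union of disjoint intervals $I$, on each of which the chains have constant length and the disks $P_\rho$ are nested. By the degree bound, the boundary points of the $P_\rho$, for $\rho\in I$, fill a segment of $\HH$ whose length is at least $1/\Delta$ times that of $\log I$.

These segments are disjoint. They all lie in the union of the segment from the boundary point of $D$ to $\zeta(0,1)$ and the segments $[\zeta(w,\sigma),\zeta(0,1)]$, where $w$ runs over the critical values in $\calO$. Therefore
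\[ \Delta^{-1}\log(1/r)\leq\log(1/s)+(2d-2)\log(1/\sigma). \qedhere \]
\end{proof}

\begin{lemma}
\label{lem:small}
Let $0<s\leq\sigma$, and let $E$ be a closed disk of radius less than $\eta(s)$ that meets $J_f$. Then for each $k\in\NN_0$, the pullbacks of $E$ of order $k$ cover $f^{-k}(E)$ and have radius less than $s$.
\end{lemma}

\begin{proof}
The bound on the radius follows from Lemma~\ref{lem:collapse}. It shows that each pullback contains at most one critical value. The covering property now follows from Lemma~\ref{lem:preimage} by induction.
\end{proof}

The last lemma of this section is standard. We call a derivation $\partial$ of a valued field \emph{nonexpanding} if $|\partial x|\leq|x|$ for all $x$.

\begin{lemma}
\label{lem:deriv}
A nonexpanding derivation of a non-archimedean field $K$ of residue characteristic zero extends to a nonexpanding derivation of the completed algebraic closure of the completion of $K$.
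\end{lemma}

\begin{proof}
The derivation extends to completions by continuity, and it extends uniquely to finite extensions. So we need only check the inequality on a finite extension of a complete field. Such an extension is tame. It is therefore obtained from an unramified extension by successively adjoining radicals that enlarge the value group \cite[Section~II.7]{Neu99}. At each step there is a generator $y$ whose powers form an orthogonal basis, and it suffices to show that $|\partial y|\leq|y|$.

In the unramified step, we may take $|y|=1$, with integral minimal polynomial $H$ satisfying $|H'(y)|=1$. Then $\partial y=-(\partial H)(y)/H'(y)$. In a radical step $y^k=a$, we have $\partial y/y=\partial a/(ka)$. Both formulas give the required bound.
\end{proof}

\section{Technical Lemmas}
\label{sec:tech}

Write $J:=J_f$, and let $\calC$ be the set of critical points in $J$, which we assume to be nonempty. Let $e_c$ be the local degree at $c\in\calC$. Fix $0<\epsilon<\min\{\sigma,|\Res(F,G)|\}$ so small that for each $x\in J$, the disk $\Dbar(x,\epsilon)$ contains at most one point of $\calC$ and no other critical point. By~\eqref{eq:res}, each such disk is mapped into $\calO$. For $c\in\calC$, there is a constant $A_c>0$ such that
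\begin{equation}
\label{eq:local}
|f'(x)|=A_c|x-c|^{e_c-1}\quad\text{and}\quad|f(x)-f(c)|=A_c|x-c|^{e_c}
\end{equation}
for all $x\in\Dbar(c,\epsilon)$.

We begin by constructing neighborhoods of $\calC$ that play the role of the nice sets of complex dynamics \cite{RL07}. For $0<\rho<\eta(\epsilon/2)$, let $\calP(\rho)$ be the set of pullbacks, of all orders, of the disks $\Dbar(c,\rho)$ with $c\in\calC$. By Lemma~\ref{lem:small}, they have radius less than $\epsilon/2$, and pullbacks of them exist along all backward orbits.

\begin{lemma}
\label{lem:nice}
Among the disks of $\calP(\rho)$ containing a given $c\in\calC$, there is a largest one $B_c(\rho)$. Its radius $b_c(\rho)$ satisfies
\begin{enumerate}
\item $b_c(\rho)\geq\rho$, and $b_c(\rho)\to0$ as $\rho\to0$;
\item $b_c(\tau^\Delta\rho)\leq\tau\,b_c(\rho)$ for $0<\tau\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E=\Dbar(c',\rho)$ with $c'\in\calC$, and suppose that $f^k(c),f^\ell(c)\in E$ with $k<\ell$. The pullback of $E$ of order $\ell-k$ at $f^k(c)$ cannot contain $E$, since $E$ is not trapped. It is therefore contained in $E$. Thus the largest pullback of $E$ containing $c$ is the one of least order, and $B_c(\rho)$ exists. Part~(a) follows from Lemma~\ref{lem:small}.

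For~(b), let $P:=B_c(\rho)$, with $f^k(P)=\Dbar(c',\rho)$. If $j<k$ and $f^j(P)$ contains a critical point $c''$, then $f^j(P)=B_{c''}(\rho)$, since otherwise $B_{c''}(\rho)$ would have a pullback strictly containing $P$. The disks $f^j(P)$ are distinct, because they are not trapped. Hence no critical point lies in two of them, and $f^k$ has degree at most $\Delta$ on $P$.

By pulling back slightly larger disks about $c'$, we see that the lower right derivative of $\log b_c$ with respect to $\log\rho$ is everywhere at least $1/\Delta$. As $b_c$ is increasing, (b) follows by integration.
\end{proof}

\begin{lemma}
\label{lem:chain}
There is no infinite sequence of disks $E_i=\Dbar(c_i,r_i)$ with $c_i\in\calC$, integers $k_i\in\NN$, and numbers $0<\tau_i\leq1$ with $\prod_{i\geq0}\tau_i>0$, such that for all $i\in\NN_0$,
\begin{itemize}
\item $E_i,f(E_i),\ldots,f^{k_i}(E_i)$ are disks of radius less than $\epsilon$, and
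\item $f^{k_i}(E_i)\subseteq\Dbar(c_{i+1},r_{i+1}/\tau_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose there is one. Choose $\rho_0$ with $b_{c_0}(\rho_0)<r_0$, and define $\rho_{i+1}:=\tau_i^\Delta\rho_i$. We claim that $r_i>b_{c_i}(\rho_i)$ for all $i$. If this holds for $i$, then $E_i$ lies in no disk of $\calP(\rho_i)$, so $f^{k_i}(E_i)\not\subseteq B_{c_{i+1}}(\rho_i)$. Thus, by Lemma~\ref{lem:nice}(b),
\[ r_{i+1}>\tau_i\,b_{c_{i+1}}(\rho_i)\geq b_{c_{i+1}}(\rho_{i+1}), \]
proving the claim. In particular, $r_i\geq r_*:=\rho_0\prod_j\tau_j^\Delta>0$.

For a disk $E$ that is not trapped, let $n(E)$ be the least $n$ with $f^n(E)\not\subseteq\calO$. The $k_i$ are bounded, because $k_i<n(E_i)\leq n(\Dbar(c_i,r_*))$. Call $\Dbar(c,r)$ a \emph{limit disk} if $c_i=c$ and $r_i\to r$ along some subsequence. Choose a limit disk $E$ with $n(E)$ minimal. Refining its subsequence, we may assume that $k_i=k$ is constant, and that the disks $E_{i+1}$ converge in the same sense to a limit disk $E'$.

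By induction on $j\leq k$, the set $f^j(E)$ is a disk whose radius is the limit of the radii of the $f^j(E_i)$, and so is at most $\epsilon$. Since $\tau_i\to1$, we obtain $f^k(E)\subseteq E'$. Then $n(E')\leq n(E)-k$, contradicting minimality.
\end{proof}

From now on, fix one $\rho$ as above, and for $c\in\calC$ set
\[ \rho_c:=b_c(\rho),\qquad D_c:=D(c,\rho_c),\qquad\zeta_c:=\zeta(c,\rho_c). \]
The open disks $D_c$ are pairwise disjoint. Let $m:=\sum_{c\in\calC}(e_c-1)$, and let $\theta_1,\ldots,\theta_m$ be the functions
\[ (z-c)^i\,\mathbf{1}_{D_c}(z)\qquad(c\in\calC,\ 0\leq i\leq e_c-2). \]
They represent local perturbations of $f$ that unfold the Julia critical points. The next lemma says that no combination of them is induced by a Lipschitz motion of $J$.

\begin{lemma}
\label{lem:unique}
Let $V$ be a non-archimedean normed $\Cv$-vector space, let $s_1,\ldots,s_m\in V$, and let $\beta:J\to V$ be a Lipschitz map such that
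\begin{equation}
\label{eq:cohom}
\beta\big(f(x)\big)-f'(x)\beta(x)=\theta(x):=\sum_{j=1}^m\theta_j(x)s_j
\quad\text{for all }x\in J.
\end{equation}
Then $\beta=0$ and $s_1=\cdots=s_m=0$.
\end{lemma}

\begin{proof}
Let $N$ be the least Lipschitz constant of $\beta$.

\medskip

\textbf{Step 1}. Let $c\in\calC$, and write $f'(x)=a(x-c)^{e_c-1}+\cdots$. As $x\to c$ in $J$, equation~\eqref{eq:cohom} gives
\[ \theta(x)=\beta\big(f(c)\big)-a(x-c)^{e_c-1}\beta(c)+O\big(|x-c|^{e_c}\big). \]
On $D_c$, the function $\theta$ is a polynomial of degree at most $e_c-2$, and $c$ is not isolated in $J$. Therefore
\begin{equation}
\label{eq:betac}
\beta(c)=0,\quad\text{and}\quad\theta=\beta\big(f(c)\big)\text{ on }D_c .
\end{equation}
It now suffices to prove that $N=0$.

\medskip

\textbf{Step 2}. We claim that there is some $\vartheta\in[1/2,1)$ such that
\begin{equation}
\label{eq:sup}
\|\beta(x)\|\leq N\epsilon/2\quad\text{and}\quad
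\big\|\beta\big(f(c)\big)\big\|\leq\vartheta NA_c\rho_c^{e_c}
\end{equation}
for all $x\in J$ and $c\in\calC$. If $x,\ldots,f^{k-1}(x)$ lie outside $\bigcup D_c$, then
\[ \beta(x)=\beta\big(f^k(x)\big)/(f^k)'(x). \]
Suppose first that the orbit of $x$ never enters $\bigcup D_c$. Then $(f^k)'(x)$ is unbounded, since otherwise the images of a small enough disk about $x$ would all be small disks free of critical points, and that disk would be trapped. As $\beta$ is bounded, we get $\beta(x)=0$.

Suppose instead that the orbit first enters at time $k\in\NN_0$, with $f^k(x)\in D_{c'}$. Choose $r<\rho_{c'}$ such that $f^k(x)\in E:=\Dbar(c',r)$. Every pullback of $E$ is strictly contained in a disk of $\calP(\rho)$. So if such a pullback contains a critical point $c$, it has radius less than $\rho_c$ and lies in $D_c$. By the choice of $k$, it follows that $f^k$ is injective on the pullback $P$ of order $k$ containing $x$. Since $\beta(c')=0$,
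\[ \|\beta(x)\|\leq\frac{Nr}{|(f^k)'(x)|}=N\rad(P)\leq N\epsilon/2 . \]
If $x=f(c)$, then $P=f(\Dbar(c,r'))$ for some $r'<\rho_c$, and so $\rad(P)<A_c\rho_c^{e_c}$. As $\calC$ is finite, the claim follows.

\medskip

\textbf{Step 3}. For distinct $x,y\in J$, define
\[ \Lambda(x,y):=\frac{\|\beta(x)-\beta(y)\|}{|x-y|}\quad\text{and}\quad E(x,y):=\Dbar(x,|x-y|). \]
Call the pair $(x,y)$ \emph{steep} if $\Lambda(x,y)>\vartheta N$. In that case $|x-y|<\epsilon$, by~\eqref{eq:sup}. A steep pair has the following properties.
\begin{enumerate}
\item If $y\in\calC$, then $\Lambda(f(x),f(y))\geq\Lambda(x,y)$, and $f$ maps $E(x,y)$ onto $E(f(x),f(y))$.
\item If $E(x,y)$ contains $c\in\calC$, then some $w\in\{x,y\}\smallsetminus\{c\}$ satisfies $\Lambda(w,c)\geq\Lambda(x,y)/\tau$, where $\tau:=|w-c|/|x-y|\leq1$.
\item If $E(x,y)$ contains no critical point, then either the conclusion of~(a) holds, or some $c\in\calC$ satisfies $\Lambda(y,c)\geq\Lambda(x,y)$ and $E(x,y)\subseteq E(y,c)$.
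\end{enumerate}

For~(a), write $y=c$. Then
\[ f'(x)\beta(x)=\big[\beta(f(x))-\beta(f(c))\big]+\big[\beta(f(c))-\theta(x)\big]. \]
The second bracket vanishes if $x\in D_c$. Otherwise $\theta(x)=0$ and $|x-c|\geq\rho_c$, so by~\eqref{eq:sup} the bracket has norm at most $\vartheta NA_c|x-c|^{e_c}$. Dividing by $A_c|x-c|^{e_c}$ and using~\eqref{eq:local} gives $\Lambda(x,c)\leq\max\{\Lambda(f(x),f(c)),\vartheta N\}$. The statement about disks also follows from~\eqref{eq:local}.

For~(b), choose $w$ with $\|\beta(w)\|\geq\|\beta(x)-\beta(y)\|$, and use $\beta(c)=0$.

For~(c), we have $\theta(x)=\theta(y)$ by~\eqref{eq:betac}, and hence
\[ \beta(x)-\beta(y)=\frac{\beta(f(x))-\beta(f(y))}{f'(x)}+\Big(\frac{f'(y)}{f'(x)}-1\Big)\beta(y). \]
Let $r:=\min\{\epsilon,\dist(y,\calC)\}>|x-y|$. Since $f'$ has no zeros or poles in $D(y,r)$, we have $|f'(y)/f'(x)-1|\leq|x-y|/r$. Thus
\[ \Lambda(x,y)\leq\max\big\{\Lambda(f(x),f(y)),\ \|\beta(y)\|/r\big\}. \]
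If $\|\beta(y)\|/r\geq\Lambda(x,y)$, then $r<\epsilon$ by~\eqref{eq:sup}, so $r=|y-c|$ for some $c\in\calC$, and $\|\beta(y)\|/r=\Lambda(y,c)$. This proves~(c).

\medskip

\textbf{Step 4}. Suppose $N>0$, so that a steep pair exists. Replace it by its image under $f$ for as long as the first alternative of~(c) applies. This process must stop, since a disk meeting $J$ is not trapped. Then (b), or the second alternative of~(c), gives a steep pair $(x_0,c_0)$ with $c_0\in\calC$. Apply~(a) to this pair, and start again.

We obtain steep pairs $(x_i,c_i)$ for which the disks $E_i:=E(x_i,c_i)$ satisfy both conditions listed in Lemma~\ref{lem:chain}. Here $\tau_i$ is the factor in~(b), or $\tau_i=1$ if (c) was used. Moreover,
\[ N\geq\Lambda(x_{i+1},c_{i+1})\geq\Lambda(x_i,c_i)/\tau_i , \]
so that $\prod\tau_i\geq\vartheta$. This contradicts Lemma~\ref{lem:chain}.
\end{proof}

We need Lemma~\ref{lem:unique} in a dual form. Let $\calM$ be the space of finite sums $\nu=\sum\lambda_x\delta_x$, with $x\in J$ and $\lambda_x\in\Cv$. For a function $g$ on $J$, write $\nu(g):=\sum\lambda_xg(x)$. Define a seminorm on $\calM$ by
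\[ \|\nu\|:=\inf\Big\{\max_{i,j}\big\{|a_i||x_i-y_i|,|b_j|\big\}\ \Big|\
\nu=\sum_ia_i(\delta_{x_i}-\delta_{y_i})+\sum_jb_j\delta_{w_j}\Big\}. \]
If $g$ takes values in a non-archimedean normed space, is bounded by $C$, and is $C$-Lipschitz, then $\|\nu(g)\|\leq C\|\nu\|$. Define a linear map $\nabla:\calM\to\calM$ by
\[ \nabla\delta_x:=\delta_{f(x)}-f'(x)\delta_x . \]
Finally, fix a basis $g_0,\ldots,g_{2d}$ of $T_f$, and set
\[ \Theta(\nu):=\big(\nu(\theta_j)\big)_j\in\Cv^m\quad\text{and}\quad T(\nu):=\big(\nu(g_j)\big)_j\in\Cv^{2d+1}, \]
where both spaces carry the maximum norm.

\begin{lemma}
\label{lem:cycles}
For any $\mathbf{a}\in\Cv^m$ and $\gamma>0$, there is some $\nu\in\calM$ with $\|\nabla\nu\|<\gamma$ and $\|\Theta(\nu)-\mathbf{a}\|<\gamma$.
\end{lemma}

\begin{proof}
Give $\calM\oplus\Cv^m$ the maximum seminorm. Let $V$ be its quotient by the closure of the subspace $\{(\nabla\nu,-\Theta(\nu)) : \nu\in\calM\}$; this is a normed space. Let $\beta(x)$ be the class of $(\delta_x,0)$, and let $s_j$ be the class of the $j$-th basis vector of $\Cv^m$. Then $\beta$ is $1$-Lipschitz and satisfies~\eqref{eq:cohom}. By Lemma~\ref{lem:unique}, the class of $(0,\mathbf{a})$ is zero, which is the assertion.
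\end{proof}

We now turn to the global estimates. In the rest of this section, $C$ denotes a positive constant depending only on $f$ and on the choices made above.

\begin{lemma}
\label{lem:key}
We have $|q|_{\zeta_c}\leq C\|q-f_*q\|$ for all $q\in\calQ$ and $c\in\calC$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the union of the segments joining $\zeta(0,1)$ to its preimages, and let $L<\infty$ be its total length. Let $\kappa>\|q-f_*q\|$, and suppose that $|q|_{\zeta_c}=M\kappa$ with $M>1$. We will show that $\log M\leq2L$, which proves the lemma.

Let $U$ be as in Proposition~\ref{prop:invariant}, and let $W$ be the component of $U$ containing $\xi_0:=f(\zeta_c)$. We first claim that every $\xi\in W$ has at least two preimages in $U$, counted with local degree. Let $I$ be the component of $f^{-1}([\xi_0,\xi])$ containing $\zeta_c$. The set $I\cap U$ is open in $I$. It is also closed, because on it $|q|=|q|\circ f\geq\min_{[\xi_0,\xi]}|q|>\kappa$. Thus $I\subseteq U$. Since $\deg_{\zeta_c}f=e_c\geq2$, the claim follows from Section~\ref{sec:berk}.

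Call a number $h>\kappa$ \emph{regular} if it is not the value of $|q|$ at a branch point of $\Gamma_q$. All but finitely many $h>\kappa$ are regular. If $|q|_\zeta$ is regular, then $\log|q|$ increases in exactly one direction at $\zeta$, with some slope $\slope(\zeta)\in\NN$, and its slopes in the other directions are $-2$ or $-\slope(\zeta)$. Because $|q|=|q|\circ f$ near $\zeta$, the increasing direction at $\zeta$ is the only one lying over the increasing direction at $f(\zeta)$. Therefore
\begin{equation}
\label{eq:slopes}
\slope(\zeta)=(\deg_\zeta f)\cdot\slope\big(f(\zeta)\big).
\end{equation}

For regular $h$, the set $Z_h:=\{\zeta : |q|_\zeta=h,\ \slope(\zeta)>2\}$ lies in $\Gamma_q$ and is finite. Each of its points has a preimage in $U$, and by~\eqref{eq:slopes} all such preimages lie in $Z_h$. By counting, each point of $Z_h$ has exactly one preimage in $U$, and $f$ permutes $Z_h$. Applying~\eqref{eq:slopes} around the cycles shows that $f$ has local degree $1$ on $Z_h$. By the claim above, then,
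\begin{equation}
\label{eq:Zh}
Z_h\cap W=\varnothing .
\end{equation}

Now let $h\in(\kappa,M\kappa)$ be regular. Along the segment from $\xi_0$ down to $f(c)$, the function $|q|$ starts at $M\kappa$ and tends to $0$. Let $\xi=\zeta(f(c),r)$ be the first point at which it equals $h$. Then $\xi\in W$, so $\slope(\xi)\leq2$ by~\eqref{eq:Zh}.

Since $f(c)\in J$, there is a largest $n\in\NN_0$ such that $f^n(\Dbar(f(c),r))\subseteq\calO$. The closed Berkovich disk with boundary point $f^n(\xi)$ has a connected image under $f$, which meets both $J\subseteq\calO$ and $\PCv\smallsetminus\calO$. This disk therefore contains a preimage of $\zeta(0,1)$, and hence $f^n(\xi)\in\Gamma_0$. At this point $|q|=h$, by Proposition~\ref{prop:invariant}, and $\slope\leq2$, by~\eqref{eq:slopes}.

Cut $\Gamma_0$ into finitely many segments on which $\log|q|$ is linear. We have shown that all but finitely many values in $(\log\kappa,\log M\kappa)$ are attained by $\log|q|$ on those segments where its slope is at most $2$ in absolute value. Thus $\log M\leq2L$.
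\end{proof}

\begin{lemma}
\label{lem:global}
We have $\|\Theta(\nu)\|\leq C\max\{\|\nabla\nu\|,\|T(\nu)\|\}$ for all $\nu\in\calM$.
\end{lemma}

\begin{proof}
For $x\in\Cv$, define $q_x:=K(x,z)\,dz^2\in\calQ$, where
\[ K(x,z):=\frac{x(x-1)}{z(z-1)(z-x)}=\frac1{z-x}+\frac{x-1}{z}-\frac{x}{z-1}. \]
Then $q_0=0$, and
\[ q_x-q_y=(x-y)\Big(\frac1{(z-x)(z-y)}-\frac1{z(z-1)}\Big)dz^2 . \]
Since $\|z-a\|_\zeta\geq\diam(\zeta)$ for all $a$, it follows that $\|q_x-q_y\|\leq|x-y|$, and that $\|q_x\|\leq1$ for $x\in J$.

Let $Z$ consist of the points $0,1,\infty$, their images under $f$, and the critical values of $f$. Let $\calQ_Z\subseteq\calQ$ be the finite-dimensional subspace of differentials with poles only in $Z$. For all but finitely many $x$, the differential
\[ \Psi_x:=f_*\big(f'(x)q_x\big)-q_{f(x)} \]
lies in $\calQ_Z$, because the poles at $f(x)$ cancel. Its coefficient at a point $w\notin Z$ is
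\[ \psi_w(x):=\sum_{f(y)=w}\frac{f'(x)K(x,y)}{f'(y)^2}-K\big(f(x),w\big). \]
The vector field $K(x,y)\,\partial/\partial x$ is regular on $\PP^1$, apart from a simple pole at $x=y$. Hence $\psi_w$ is a rational section of the pulled-back tangent bundle, with at most simple poles at the preimages of $w$. These poles cancel, so $\psi_w\in T_f$. Choose points $w_j\notin Z$ at which evaluation gives coordinates on $\calQ_Z$, and let $Q_j$ be the dual basis. Then
\[ \Psi_x=\sum_j\psi_{w_j}(x)Q_j . \]
This is an identity of rational functions of $x$ and $z$, so it holds for every $x\in J$.

Given $\nu=\sum\lambda_x\delta_x$, let $\gamma:=\max\{\|\nabla\nu\|,\|T(\nu)\|\}$ and $q:=\sum\lambda_xf'(x)q_x$. Then
\[ f_*q-q=(\nabla\nu)(x\mapsto q_x)+\sum_j\nu(\psi_{w_j})Q_j \]
has norm at most $C\gamma$. By Lemma~\ref{lem:key}, we have $|q|_{\zeta_c}\leq C\gamma$ for each $c\in\calC$.

Next, let $\widehat\nu(z):=\sum\lambda_x/(z-x)$. We have
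\[ \frac{q}{dz^2}-f'(z)\widehat\nu(z)
=\sum_x\lambda_x\bigg[\frac{f'(x)-f'(z)}{z-x}+\frac{(x-1)f'(x)}{z}-\frac{xf'(x)}{z-1}\bigg]. \]
Since $G^2f'$ is a polynomial of degree at most $2d-2$, the bracket multiplied by $G(x)^2$ is a polynomial in $x$ of degree at most $2d$. So the bracket has the form $\sum_jg_j(x)h_j(z)$, for fixed $h_j\in\Cv(z)$. It follows that $\|\widehat\nu\|_{\zeta_c}\leq C\gamma$.

Finally, expand $\widehat\nu$ as a Laurent series on $r<|z-c|<\rho_c$, with $r$ close to $\rho_c$. The coefficient of $(z-c)^{-i-1}$ is $\sum_{x\in D_c}\lambda_x(x-c)^i$, and its absolute value is at most $\rho_c^{i+1}\|\widehat\nu\|_{\zeta_c}$. The entries of $\Theta(\nu)$ are among these coefficients.
\end{proof}

\section{Proofs of the theorems}
\label{sec:main}

For a normalized map $f$, let $\calS_f$ be the subspace of all $g\in T_f$ for which there is a Lipschitz function $\alpha:J_f\to\Cv$ with
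\[ g(x)=\alpha\big(f(x)\big)-f'(x)\alpha(x)\quad\text{for all }x\in J_f. \]
These are the directions in which the Julia set moves to first order.

Derivations supply such directions. If $\partial$ is a nonexpanding derivation of $\Cv$, let $\partial f\in T_f$ be the result of differentiating $f$ with $z$ held constant. The chain rule $\partial(f(x))=(\partial f)(x)+f'(x)\,\partial x$ shows, with $\alpha=\partial$, that
\begin{equation}
\label{eq:derivS}
\partial f\in\calS_f .
\end{equation}
All three theorems will follow from~\eqref{eq:derivS} and the next proposition, both applied over suitable extensions of $\Cv$.

\begin{proposition}
\label{prop:trans}
If $f$ is normalized and has $m$ critical points in $J_f$, counted with multiplicity, then $\dim\calS_f\leq2d+1-m$.
\end{proposition}

\begin{proof}
Suppose that $\calS_f$ has codimension $k<m$. Choose the basis of $T_f$ so that $g_k,\ldots,g_{2d}$ span $\calS_f$. For $j\geq k$, we have $\nu(g_j)=(\nabla\nu)(\alpha_j)$ for a fixed Lipschitz function $\alpha_j$, and hence $|\nu(g_j)|\leq C\|\nabla\nu\|$ for all $\nu\in\calM$.

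Let $0<\gamma<1$. By Lemma~\ref{lem:cycles}, there are $\nu_1,\ldots,\nu_m\in\calM$ such that $\|\nabla\nu_i\|<\gamma$ and $\Theta(\nu_i)$ is within $\gamma$ of the $i$-th basis vector. Since $k<m$, some combination $\nu=\sum a_i\nu_i$ with $\max|a_i|=1$ annihilates $g_0,\ldots,g_{k-1}$. Then
\[ \|\Theta(\nu)\|=1,\qquad\|\nabla\nu\|<\gamma,\qquad\|T(\nu)\|\leq C\gamma . \]
For small $\gamma$, this contradicts Lemma~\ref{lem:global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{RIGID}]
\textbf{Step 1}. The minors of the differential are analytic, so we are free to shrink the parameter polydisk about $0$ and rescale it. After a conjugation, we may thus assume that every $f_t=F_t/G_t$ is in the normalized form of Section~\ref{sec:normal}. By passivity, we may also assume that
\begin{equation}
\label{eq:bounded}
f_t^k\big(c_i(t)\big)\in\calO\quad\text{for all }t\in\calO^n,\ k\in\NN_0,\text{ and }i.
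\end{equation}
The resultant of $F_t$ and $G_t$ is a unit of $\Cv\langle t\rangle$, so it has constant absolute value $\gamma\in(0,1]$.

Fix $c=c_i$, and put $z_k(t):=f_t^k(c(t))$. By~\eqref{eq:res} and~\eqref{eq:bounded}, we have $|G_t(z_k(t))|\geq\gamma$ for all $t$. It follows by induction that $z_k\in\Cv\langle t\rangle$ has Gauss norm at most $1$, and that $G_t(z_k)$ is a unit whose inverse has norm at most $1/\gamma$.

Give the fraction field of $\Cv\langle t\rangle$ the Gauss norm, and let $L$ be the completed algebraic closure of its completion. The field $L$ satisfies our standing hypotheses on $\Cv$. The family defines a single normalized map $\mathbf f\in\Rat_d(L)$, whose critical divisor is at least $\sum_i[c_i]$.

\medskip

\textbf{Step 2}. We claim that $c\in J_{\mathbf f}$. Its orbit $(z_k)$ stays in the unit disk, so otherwise some disk of radius $r>0$ about $c$ in $L$ is trapped. Choose $u\in\Cv$ with $0<|u|<\gamma r$. For a new variable $s$, let $w_k:=\mathbf f^k(c+us)$. Then
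\[ |w_k(s)-z_k|\leq|u|/r<\gamma\quad\text{for all }s\in L\text{ with }|s|\leq1. \]
If $w_k\in\Cv\langle t,s\rangle$, this says that $w_k-z_k$ has Gauss norm less than $\gamma$. Then $G_t(w_k)$ is a unit, and so $w_{k+1}\in\Cv\langle t,s\rangle$. By induction, every $w_k$ lies in $\Cv\langle t,s\rangle$ and has norm at most $1$. Setting $t=0$ shows that $\Dbar(c(0),|u|)$ is trapped for $f_0$. This contradicts $c(0)\in J_{f_0}$ and proves the claim.

\medskip

\textbf{Step 3}. The derivations $\partial/\partial t_j$ are nonexpanding for the Gauss norm, so they extend to nonexpanding derivations of $L$, by Lemma~\ref{lem:deriv}. By~\eqref{eq:derivS}, the vectors $\partial\mathbf f/\partial t_j$ all lie in $\calS_{\mathbf f}$. By Step~2 and Proposition~\ref{prop:trans}, this space has dimension at most $2d+1-m$ over $L$. Hence all larger minors of the differential vanish identically.
\end{proof}

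\begin{proof}[Proof of Theorem~\ref{MAIN}]
\textbf{Step 1}. We show that every nonempty open set $W\subseteq\Rat_d(\Cv)$ contains a hyperbolic map. After conjugating and shrinking $W$, we may assume that all maps in $W$ are normalized and have only simple critical points. Choose $f\in W$ for which the number of critical orbits not contained in $\calO$ is maximal.

Parametrize a small neighborhood of $f$ in $W$ by $t\in\calO^{2d+1}$, with $f_0=f$ and with all critical points marked. If the neighborhood is small enough, the critical orbits that leave $\calO$ for $t=0$ do so for all $t$. By maximality, the others stay in $\calO$ for all $t$. As in Step~1 of the previous proof, the latter orbits consist of elements of $\Cv\langle t\rangle$ of norm at most~$1$, so these critical points are passive. The family has rank $2d+1$. By Theorem~\ref{RIGID}, no critical point of $f$ lies in $J_f$.

\medskip

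\textbf{Step 2}. We prove (a)$\Rightarrow$(b). Let $f$ be normalized and hyperbolic. By \cite[Section~3]{BL22} and~\eqref{eq:tame}, we have $(f^n)^\natural(\zeta)=\|(f^n)'\|_\zeta$ on $\JBerkf$. By compactness, there is some $\mu\in(0,1]$ such that $\|f'\|_\zeta\geq\mu$ on $\JBerkf$. Choose $0<\epsilon<|\Res(F,G)|$ such that no disk of radius $\epsilon$ meeting $\JBerkf$ contains a critical point.

Given $\zeta\in\JBerkf$, let $r_j:=2\|(f^j)'\|_\zeta$. Then $r_0=2$, and $r_j>\diam(f^j(\zeta))$ by~\eqref{eq:tame}. Suppose that $r_n<\epsilon$, and let $k\geq1$ be the least index such that $r_k,\ldots,r_n<\epsilon$. Then $r_k\geq\mu\epsilon$. For $k\leq j\leq n$, let $E_j$ be the closed disk of radius $r_j$ about $f^j(\zeta)$. These disks contain no poles or critical points, so $f(E_j)=E_{j+1}$ for $j<n$. The disk $E_k$ is not trapped, because the corresponding Berkovich disk is a neighborhood of a Julia point. Lemma~\ref{lem:collapse} gives $r_n\geq\eta(\mu\epsilon)$. Thus~\eqref{eq:bc} holds with $\delta=\eta(\mu\epsilon)/2$.

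\medskip

\textbf{Step 3}. The implication (b)$\Rightarrow$(c) is \cite[Theorem~1.1]{BL22}; that the conjugacy maps $\JBerkf$ onto $\JBerkg$ is shown in Step~5 of its proof. The implication (c)$\Rightarrow$(d) is trivial.

Since $J_f$ is completely invariant and has no isolated points, $f$ is hyperbolic if and only if $f|_{J_f}$ is locally injective. This property is preserved by topological conjugacy. So if (d) holds, the maps near $f$ are either all hyperbolic or all non-hyperbolic, and Step~1 rules out the second case. This proves (d)$\Rightarrow$(a). Combined with (a)$\Rightarrow$(d), it also proves that hyperbolicity is an open condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MODULI}]
If $r+s=0$, then $k_f$ is algebraic over $\QQ$. In that case $f$ is conjugate to a map over $\overline\QQ$, which has good reduction, and so $J_f=\varnothing$. It therefore suffices to prove the lower bound $r+s$.

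Assume $f$ is normalized. By \cite{Kap42}, the field $\Cv$ embeds isometrically in the field of Hahn series $k((u^{\RR}))$, where $k$ is the residue field of $\Cv$. Julia points remain Julia points over this larger field, so we may assume that it is $\Cv$. If $\delta$ is a derivation of $k$, and $\varphi:\RR\to\QQ$ is $\QQ$-linear, then
\[ \sum a_\gamma u^\gamma\mapsto\sum\delta(a_\gamma)u^\gamma
\quad\text{and}\quad
\sum a_\gamma u^\gamma\mapsto\sum\varphi(\gamma)a_\gamma u^\gamma \]
are nonexpanding derivations.

Choose $y_1,\ldots,y_r\in k_f$ of absolute value $1$ with algebraically independent residues, and $y_{r+1},\ldots,y_{r+s}\in k_f^\times$ with multiplicatively independent absolute values. We can then choose $\partial_1,\ldots,\partial_r$ of the first kind and $\partial_{r+1},\ldots,\partial_{r+s}$ of the second kind so that the reduction of the matrix $(\partial_iy_j/y_j)$ is block triangular, with identity matrices on the diagonal. In particular, $(\partial_iy_j)$ is invertible.

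Write $y_j=\Phi_j(f)$, where $\Phi_j$ is a conjugation-invariant rational function on $\Rat_d$, defined over $\QQ$ and regular at $f$. Then $\partial_iy_j=d\Phi_j(\partial_if)$. Hence the $r+s$ vectors $\partial_if\in\calS_f$ are independent modulo the tangent space to the conjugacy class of $f$. That tangent space has dimension $3$. It consists of the vectors $\alpha\circ f-f'\alpha$ with $\alpha$ a polynomial of degree at most $2$, so it too lies in $\calS_f$. By Proposition~\ref{prop:trans}, the number $m$ of Julia critical points satisfies $r+s+3\leq2d+1-m$. That is, $r+s\leq2d-2-m$.
\end{proof}

\section{Examples}
\label{sec:ex}

Our first example shows that the bounds of Theorems~\ref{RIGID} and~\ref{MODULI} are attained. The second shows why the method is confined to residue characteristic zero.

\begin{example}
For $a\in\Cv$ with $0<|a|<1$, let
\[ f_a(z):=\frac{a(z+1)^2}{z}. \]
The critical points are $\pm1$. We have $-1\mapsto0\mapsto\infty$, and $\infty$ is a repelling fixed point with multiplier $1/a$. So $-1$ is a passive Julia critical point throughout the family. As the multiplier varies, these maps and their conjugates form a family of rank $4$, which is $2d+1-m$ for $d=2$ and $m=1$.

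The multiplier $1/a$ is algebraic over the field of moduli, so $s\geq1$. By Theorem~\ref{MODULI}, the critical point $1$ lies in the Fatou set, and equality holds in that theorem. By Theorem~\ref{MAIN}, no $f_a$ is $J$-stable in $\Rat_2(\Cv)$, but each is a limit of maps with bounded contraction.
\end{example}

\begin{example}
\label{ex:padic}
Over $\CC_3$, consider the tame map $f(z)=z^2$ and the differential
\[ q:=\frac{dz^2}{z(z^2+z+1)}. \]
A direct computation gives $f_*q=-q/2$ and $\|q\|=1$, so that $\|q-f_*q\|=1/3$. For $1/3<r<1$, however, the function $|q|$ takes the value $r$ at $\zeta(0,r)$, and the value $r^2$ at its image. Thus Proposition~\ref{prop:invariant} fails in positive residue characteristic, even in the absence of wild ramification.
\end{example}

\begin{remark}
In complex dynamics, rigidity theorems must exclude the flexible Latt\`es maps, for which some nonzero $q\in\calQ$ satisfies $f_*q=q$. No such exception appears in Theorem~\ref{RIGID}. Indeed, Lemma~\ref{lem:key} shows that a map over $\Cv$ admitting such a $q$ has no Julia critical points.
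\end{remark}

\end{document}
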